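# Sharp strong well-posedness for degenerate stable Kolmogorov chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to the borderline cases, the Hölder exponents that guarantee pathwise uniqueness for a chain of $n$ differential equations in $\mathbb R^d$ whose first level is driven by a symmetric $\alpha$-stable noise, $0<\alpha\le2$. Each level of the drift has an explicit threshold in each variable. Above these thresholds, a unique strong solution starts from every point. If $d\ge2$ and a single exponent lies below its threshold, pathwise uniqueness can fail, even for a drift that is Lipschitz in all the other variables. On the degenerate levels, the threshold is the maximum of the weak uniqueness threshold and one of the numbers $\frac12,\frac34,\frac56,\dots$, which do not depend on the noise. These numbers come from a velocity averaging estimate along rough families of curves, which we prove by induction on scales.

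**MSC:** Primary: 60H10, 60H50; Secondary: 35K65, 60G52.

## 1. Introduction

Let $Z$ be a non-degenerate symmetric $\alpha$-stable process in $\mathbb R^d$, with $\alpha\in(0,2]$. On a time interval $[0,T]$, we study the stochastic differential equation (SDE)

$$
\begin{cases}
dX_1=F_1(t,X_1,\dots,X_n)\,dt+dZ,\\
dX_i=\big[A_{i,i-1}X_{i-1}+F_i(t,X_i,\dots,X_n)\big]\,dt,\qquad 2\le i\le n,
\end{cases}
\tag{1.1}
$$

where each $X_i$ takes values in $\mathbb R^d$ and the matrices $A_{i,i-1}$ are invertible. Marino [20] proved Schauder estimates for its generator, as a step towards the weak and strong well-posedness of (1.1). Here we find the regularity that strong well-posedness requires.

Set $H_j:=j-1+1/\alpha$, and suppose that $F_i$ is $\beta_{ij}$-Hölder in $x_j$, uniformly in the other variables. We prove that (1.1) is strongly well posed if $\beta_{ij}>\beta^*_{ij}$ for all $i\le j$, where

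$$
\beta^*_{1j}=1-\frac1{2H_j},\qquad
\beta^*_{ij}=\max\Big\{\frac{H_{i-1}}{H_j},\ 1-\frac1{2(j-i+1)}\Big\}\quad(i\ge2).
\tag{1.2}
$$

We also prove that no entry of this matrix can be lowered when $d\ge2$. For example, for Brownian noise and $n=4$,

$$
(\beta^*_{ij})=\begin{pmatrix}0&2/3&4/5&6/7\\ &1/2&3/4&5/6\\ &&3/5&3/4\\ &&&5/7\end{pmatrix}.
$$

The known criterion for Brownian chains [5] imposes the top entry of each column on the whole column.

**Related Results.** For $n=1$, (1.2) is the condition $\beta>1-\alpha/2$ of Veretennikov [25], Priola [23] and Chen, Zhang and Zhao [7]. Tanaka, Tsuchiya and Watanabe [24] showed that weak uniqueness can fail below $1-\alpha$.

For chains, weak uniqueness was studied by Chaudru de Raynal and Menozzi [6] when $\alpha=2$, and by Marino and Menozzi [21] when $\alpha\in(1,2)$. The quotients $H_{i-1}/H_j$ come from their Peano-type examples.

Strong uniqueness above the exponents $1-1/(2H_j)$ is due to Chaudru de Raynal [4] for $n=\alpha=2$, to Chaudru de Raynal, Honoré and Menozzi [5] for $\alpha=2$ and any $n$, and to Hao, Wu and Zhang [15] for $n=2$ and $\alpha\in(1,2)$. These works use the Zvonkin transform. They allow non-linear links and multiplicative noise, which we do not consider. Gerencsér [13] obtained the analogous exponent for integrated fractional noise.

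Smaller exponents have been reached for $n=2$. Lucertini, Menozzi and Pagliarani [19] treat a class of equations with autonomous first level, and the recent preprint [26] reaches the exponent $1/2$ in the position variable under a mixed Hölder assumption. The value $1/2$ is also the uniqueness threshold for the random velocity fields of Colombo, Hess-Childs and Rowan [9].

On the negative side, Hess-Childs and Rowan [16] proved that the exponent $1-1/(2H)$ is sharp for non-degenerate fractional noise of index $H\in(0,1)$. Our counterexample follows their idea of a random drift that amplifies a small separation over infinitely many stages.

**Mathematical Outline.** The exponents have a simple heuristic explanation. A component of the drift with frequency $\lambda$ in $x_j$ has size $\lambda^{-\beta}$. If it decorrelates along the solution in a time $\tau=\lambda^{-1/m}$, its time integral has size $\lambda^{-\beta}\tau^{1/2}$. This is smaller than the wavelength when $\beta>1-1/(2m)$. The noise provides $m=H_j$. However, a drift that does not depend on $x_{k-1}$ cannot follow the displacement of order $t^{j-k+1}x_{k-1}$ that this variable induces on $x_j$. This provides the better value $m=j-k+1$.

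The second effect is a higher-order form of velocity averaging [14], which was applied to rough Newton equations in [3]. It holds only on average over the initial point. We need it along the unknown flow, which is not measure preserving, and which we control only outside an exceptional set. Our main tool, Lemma 4, is an averaging estimate for an arbitrary set of curves whose pairwise differences are nearly linear. We prove it by induction on scales, in the spirit of [22, 1].

We then add the frequencies of the drift one at a time, using averaged fields and Young integration as in Catellier and Gubinelli [2]. This produces a solution that is a function of the noise, on an event of high probability. Weak uniqueness identifies every solution with it, as in Cherny's theorem [8]. Finally, a scaling argument removes the exceptional event.

**Organization of the paper.** Section 2 states the results. Section 3 derives strong well-posedness from two propositions. The first is proved in Section 4, and the second in Sections 5 and 6. Section 7 contains the counterexamples. Two elementary lemmas are proved in the Appendix.

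## 2. Setting and Main Results

### 2.1 Considered Dynamics

We write $x=(x_1,\dots,x_n)\in\mathbb R^{nd}$, and $|\cdot|$ always denotes the maximum norm. We assume throughout:

**(ND)** $\mathbb E e^{i\xi\cdot Z(t)}=e^{-t\Psi(\xi)}$, where $\Psi(\xi)=\int_{\mathbb S^{d-1}}|\xi\cdot s|^\alpha\mu(ds)\ge c|\xi|^\alpha$ for a finite symmetric measure $\mu$.

**(H)** Each $A_{i,i-1}$ is invertible.

Brownian and cylindrical noises are included. After replacing $x_i$ by $(A_{i,i-1}\cdots A_{2,1})^{-1}x_i$, we may assume that every $A_{i,i-1}$ is the identity. Then (1.1) reads

$$
dX=\big[AX+F(t,X)\big]dt+B\,dZ,\qquad Ax=(0,x_1,\dots,x_{n-1}),\quad Bz=(z,0,\dots,0).
\tag{2.1}
$$

A solution is a càdlàg process satisfying (2.1), adapted to a filtration for which $Z$ is a Lévy process. The generator is $\mathcal L_t=\langle Ax+F(t,x),D\rangle+L_\alpha$, where the generator $L_\alpha$ of $Z$ acts on $x_1$. We set $O(t):=\int_0^te^{(t-u)A}B\,dZ(u)$.

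**Lemma 1 (Smoothing Effect).** *Define $O^\flat$ like $O$, keeping only the compensated jumps of $Z$ of size at most $1$, with $O^\flat=O$ if $\alpha=2$. The density of $O^\flat(t)$ and each of its derivatives are bounded in $L^1$, uniformly for $t\in[1,2]$. The same holds for the density $p^{ou}$ of $O(1)$.*

We will use the following standard *compactness principle*. Let $F^{(N)}$ be uniformly bounded drifts with $\int_0^T\sup_x|F^{(N)}-F|\,dt\to0$, where $F$ is continuous in $x$. Let $X^{(N)}$ be corresponding solutions with tight initial values. The paths $X^{(N)}(t)-e^{tA}X^{(N)}(0)-O(t)$ are equi-Lipschitz. Hence $(X^{(N)},Z)$ is tight, and its limit points solve (2.1). The same holds for pairs of solutions with a common noise. In particular, weak solutions exist when $F$ is bounded and uniformly continuous in $x$, uniformly in $t$.

### 2.2 Intrinsic Time Scale and Associated Hölder Classes

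Let $1\le i\le k\le n$. A Borel map $f:[0,T]\times\mathbb R^{nd}\to\mathbb R^{nd}$ is an *elementary drift of type $(i,k)$*, with exponents $\beta_k,\dots,\beta_n\in(0,1]$, if:

- only its $i$-th block is non-zero, and it depends only on $(t,x_k,\dots,x_n)$;
- $f(\cdot,0)$ is bounded;
- there is a constant $K$ such that $|f(t,x)-f(t,x')|\le K|x_j-x_j'|^{\beta_j}$ whenever $x$ and $x'$ differ only in the $j$-th block, $j\ge k$.

We denote the least such $K$ by $[f]$. For a finite sum $F=\sum f$ of elementary drifts, we put $[F]:=\sum[f]$.

The dilations adapted to (2.1) are $\mathbb T_hx:=(h^{H_l}x_l)_l$. If $X$ is a solution, then $t\mapsto\mathbb T_h^{-1}X(s+ht)$ solves (2.1) with noise $h^{-1/\alpha}(Z(s+ht)-Z(s))$ and drift

$$
F_{s,h}(t,x):=h\,\mathbb T_h^{-1}F(s+ht,\mathbb T_hx).
\tag{2.2}
$$

This operation preserves types and exponents. It multiplies the $j$-th Hölder constant of a summand of type $(i,k)$ by $h^{\beta_jH_j-H_{i-1}}$, where $H_0=1/\alpha-1$.

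### 2.3 Assumptions and Main Results

For $k\le j$, define

$$
m_{kj}:=\begin{cases}H_j,&k=1,\\ j-k+1,&k\ge2.\end{cases}
$$

We consider the following conditions.

**(S)** $F$ is a finite sum of elementary drifts.

**(W)** Each summand, of type $(i,k)$, satisfies $\beta_j>H_{i-1}/H_j$ for all $j\ge k$.

**(R)** Each summand, of type $(i,k)$, satisfies $\beta_j>1-1/(2m_{kj})$ for all $j\ge k$.

We write **(A)** for the conjunction of (ND), (H), (S), (W) and (R).

**Theorem 1 (Strong Well-Posedness).** *Under (A), for every initial point, Equation (2.1) has a strong solution and pathwise uniqueness holds.*

**Theorem 2 (Sharpness).** *Assume (ND) and (H). Let $i\le k\le j$ and $\beta\in(0,1)$. In each case below, there is a bounded elementary drift of type $(i,k)$, with $\beta_j=\beta$ and all other exponents equal to $1$, for which pathwise uniqueness fails from the origin.*

*(a) $\beta<H_{i-1}/H_j$. In this case uniqueness in law fails too.*

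*(b) $d\ge2$ and $\beta<1-1/(2m_{kj})$. If moreover $\beta>H_{i-1}/H_j$, the equation has a unique weak solution and no strong solution.*

Taking one summand of type $(i,i)$ for each $i$ gives (1.2). For $i=k=1$, condition (R) implies (W).

**Remark (Two Special Cases).** For a diagonal term $F_i(t,x_i)$ with $i\ge3$, or with $i=2$ and $\alpha\le1$, condition (W) implies (R). Such a term needs no more regularity for pathwise uniqueness than for uniqueness in law.

The higher-order Langevin equation $y^{(n)}=f(t,y,\dots,y^{(m-1)})+\dot Z$, with $m<n$, has type $(1,n-m+1)$. For $\alpha\ge1/3$ and bounded $\beta$-Hölder $f$, its threshold is $1-1/(2m)$, whatever the order $n$.

**Remark (About the Assumptions).** We do not decide the cases of equality, nor the necessity of (R) when $d=1$. Theorem 1 also covers blocks of decreasing dimensions with surjective $A_{i,i-1}$. Indeed, in suitable bases these matrices are coordinate projections, and one can complete each block to dimension $d$ with coordinates on which $F$ does not depend.

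Below, $C$ and $c$ are positive constants that depend on $n$, $d$, the law of $Z$, and the list of types and exponents. They do not depend on $\sup|F|$ unless we say so.

## 3. Proof through Averaging Approach

Under (W), there is $\kappa_0>0$ such that

$$
[F_{s,h}]\le h^{\kappa_0}[F],\qquad 0<h\le1.
\tag{3.1}
$$

We can therefore work mostly on $[0,1]$, with $[F]$ small.

### 3.1 Law of a Solution

**Proposition 1 (Weak Uniqueness and Density).** *Let $F$ be bounded and satisfy (S) and (W).*

*(i) The law of $(X,Z)$ is determined by the law of $X(0)$.*

*(ii) If $[F]\le1$, then for every solution on $[0,1]$ and every Borel $u:\mathbb R^{nd}\to[0,1]$,*

$$
\mathbb E\,u(X(1))\le C\Big(\sup_Q\int_Qu\,dx\Big)^c,
$$

*where $Q$ ranges over the unit cubes.*

### 3.2 Flow outside a Small Set

Fix an even smooth function $\chi$ on $\mathbb R^d$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $N\ge0$, let $F^N$ be the image of $F$ under the Fourier multiplier $\prod_l\chi(2^{-N}\xi_l)$. Let $X^N(x,z)$ be the solution of (2.1) with drift $F^N$, initial point $x$ and càdlàg driving path $z$.

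**Proposition 2 (Lipschitz Flow).** *Assume (A) and let $\varepsilon_0>0$. There are $\sigma_0,C_0>0$ with the following property. If the summands of $F$ are bounded and $[F]\le\sigma_0$, there is a Borel set $G$ of pairs $(x,z)$ such that:*

*(i) $\int_Q\mathbb P((x,Z)\notin G)\,dx\le C_0[F]$ for every unit cube $Q$;*

*(ii) for $(x,z)\in G$, the paths $X^N(x,z)$ converge uniformly on $[0,1]$ to a path $\Phi(x,z)$;*

*(iii) if $(x,z),(x',z)\in G$ and $t\le1$, then*

$$
\big|\Phi(x,z)(t)-\Phi(x',z)(t)-e^{tA}(x-x')\big|\le\varepsilon_0|x-x'|.
$$

### 3.3 Conclusion of Proof

Suppose first that the summands of $F$ are bounded. In the setting of Proposition 2, every solution $X$ on $[0,1]$, with possibly random initial value, satisfies

$$
X=\Phi(X(0),Z)\quad\text{almost surely on }\{(X(0),Z)\in G\}.
\tag{3.2}
$$

Indeed, by compactness and Proposition 1(i), the triple $(X(0),Z,X^N(X(0),Z)-O)$ converges in law to $(X(0),Z,X-O)$. The law of its first two entries is fixed. The convergence therefore extends to bounded test functions that are Borel in these entries and continuous in the third. Testing with $\mathbf 1_G\min(1,\sup_t|X-\Phi|)$ gives (3.2).

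#### 3.3.1 Scaling Argument

Let $X,X'$ be solutions with the same noise and initial point, and put $\delta=X-X'$. We show that $\delta$ vanishes almost surely on a random initial interval. Define

$$
D(h):=\max_l\,(l-1)!\,h^{1-l}|\delta_l(h)|,
$$

which is comparable to $h^{1/\alpha}|\mathbb T_h^{-1}\delta(h)|$. For small $h$ we have $[F_{0,h}]\le1$. The rescaled difference $\tilde\delta$ then satisfies $|\tilde\delta'|\le C(1+|\tilde\delta|)$ and $\tilde\delta(0)=0$. Consequently,

$$
D(h)\le Ch^{1/\alpha}.
\tag{3.3}
$$

Fix $\varepsilon_0$ with $1+n!\,\varepsilon_0<2^{1/\alpha}$. For small $h$, let $G_h$ be the set given by Proposition 2 for the drift $F_{h,h}$. Apply Proposition 1(ii) to $F_{0,h}$ and $u(x)=\mathbb P((x,Z)\notin G_h)$. The increments of $Z$ after time $h$ are independent of $X(h)$. By (3.1), the rescaled initial value and noise of $X$ on $[h,2h]$ therefore lie outside $G_h$ with probability at most $Ch^{c}$. The same is true for $X'$.

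By the Borel–Cantelli lemma, almost surely both pairs lie in $G_h$ for all small dyadic $h$. For these $h$, (3.2) and Proposition 2(iii) give

$$
\sup_{t\le h}\big|\mathbb T_h^{-1}\big(\delta(h+t)-e^{tA}\delta(h)\big)\big|\le\varepsilon_0|\mathbb T_h^{-1}\delta(h)|.
\tag{3.4}
$$

The binomial formula gives $|(e^{hA}\delta(h))_l|\le D(h)(2h)^{l-1}/(l-1)!$. Hence $D(2h)\le(1+n!\,\varepsilon_0)D(h)$. Together with (3.3), this yields

$$
D(h)\le C(1+n!\,\varepsilon_0)^\nu(2^{-\nu}h)^{1/\alpha}\longrightarrow0\qquad(\nu\to\infty).
$$

Thus $\delta(h)=0$ for all small dyadic $h$. By (3.4), $\delta$ vanishes on an initial interval.

#### 3.3.2 General Time and Unbounded Drifts

Let $T_*:=\inf\{t:\delta(t)\ne0\}\wedge T$. Since $\delta$ is continuous, $\delta(T_*)=0$. Condition on the past at time $T_*$. On $\{T_*<T\}$, the shifted processes solve an equation of the same class from a common point. They agree on a further interval, which contradicts the definition of $T_*$. Hence $T_*=T$ almost surely, and pathwise uniqueness holds. The Yamada–Watanabe theorem [17] then provides a strong solution.

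In the general case, replace $F(t,x)$ by $F(t,\pi_Kx)$, where $\pi_K$ is the coordinatewise projection onto $[-K,K]^{nd}$. The new drift satisfies (A) and has bounded summands. A solution of the original equation, stopped when it leaves the cube, can be continued as a solution of the new one. This gives pathwise uniqueness and consistent strong solutions up to the exit times. Since $F$ has linear growth, Grönwall's lemma excludes explosion. This proves Theorem 1. ∎

## 4. Estimates on the Law

We prove Proposition 1 by a one-step approximation in the manner of Debussche and Fournier [10], applied to signed measures.

Let $\mu_t$ be either the law of $X(t)$, or the difference of the laws at time $t$ of two solutions with the same initial distribution. In the second case, set $\mu_t=0$ and $F(t,\cdot)=0$ for $t<0$. We write $\|\cdot\|$ for the total variation norm. For the test functions used below, Itô's formula gives

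$$
\mu_t(\psi(t,\cdot))-\mu_s(\psi(s,\cdot))=\int_s^t\mu_u\big((\partial_u+\mathcal L_u)\psi\big)\,du.
\tag{4.1}
$$

**Lemma 2 (One-Step Control).** *If $[F]\le1$ and (4.1) holds on $[0,1]$, then for $g\in C_b^3$,*

$$
|\mu_1(g)|\le\big(\|p^{ou}*g\|_\infty+C[F]^{\alpha/2}\|g\|_{C^3}\big)\sup_{t\in[0,1]}\|\mu_t\|.
$$

*Proof.* We have $|F-F^0|+|DF^0|+|D^2F^0|\le C[F]$. Let $\theta_t(x)$ be the value at time $1$ of the solution of $\dot y=Ay+F^0(\cdot,y)$ with $y(t)=x$. Grönwall's lemma gives

$$
|D\theta_t-e^{(1-t)A}|+|D^2\theta_t|\le C[F].
$$

Put $g_t(y)=\mathbb E g(y+O(1-t))$ and $\psi(t,x)=g_t(\theta_t(x))$. The function $\theta_t(x)$ is constant along the characteristics of $Ax+F^0$. Moreover, $-\partial_tg_t$ is the generator of the process $e^{(1-t)A}BZ$ applied to $g_t$. Therefore

$$
(\partial_t+\mathcal L_t)\psi=\langle F-F^0,D\psi\rangle+L_\alpha q(0),
$$

where

$$
q(z)=g_t(\theta_t(x+Bz))-g_t(\theta_t(x)+e^{(1-t)A}Bz).
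$$

The bounds on $\theta_t$ imply $|q(z)|\le C\|g\|_{C^3}\min(1,[F]|z|)$ for all $z$, and $|D^2q(z)|\le C\|g\|_{C^3}[F]$ for $|z|\le1$. The Lévy measure is symmetric and integrates $|z|^{\alpha/2}$ at infinity. Hence

$$
|(\partial_t+\mathcal L_t)\psi|\le C[F]^{\alpha/2}\|g\|_{C^3}.
$$

Since $|\psi(0,\cdot)|\le\|p^{ou}*g\|_\infty$, the claim follows from (4.1). ∎

*Proof of Proposition 1.* By scaling we may assume $[F]\le1$. Let $\varphi$ be the kernel for which $F^0=F*\varphi$, and put $\varphi_r=(\det\mathbb T_r)^{-1}\varphi\circ\mathbb T_r^{-1}$.

Let $r\le1$, $h=r^{1-a}$ and $\rho=r/h=r^a$, where $a>0$ is small. Take $g=u*(\varphi_r-\varphi_{r/2})$ with $|u|\le1$. The rescaled function $\tilde g=g\circ\mathbb T_h$ satisfies $\|\tilde g\|_{C^3}\le C\rho^{-3H_n}$. By Lemma 1, it also satisfies $\|p^{ou}*\tilde g\|_\infty\le C\rho^{H_1}$. Apply Lemma 2 to the interval $[t-h,t]$, rescaled by (2.2), and take the supremum over $u$. We get

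$$
\|\mu_t*(\varphi_r-\varphi_{r/2})\|\le C\big(\rho^{H_1}+h^{\kappa_0\alpha/2}\rho^{-3H_n}\big)\sup_{s\le t}\|\mu_s\|.
$$

For small $a$, the bracket is at most $Cr^c$. Summing over $r,r/2,r/4,\dots$ gives

$$
\|\mu_t-\mu_t*\varphi_r\|\le Cr^c\sup_{s\le t}\|\mu_s\|.
\tag{4.2}
$$

This holds at $t=1$ for a law, and at every $t$ for a difference of laws.

For (ii), we deduce $\mu_1(u)\le Cr^{-C}\sup_Q\int_Qu+Cr^c$, and we optimize in $r$.

For (i), let $\mu_t$ be a difference of laws. Use (4.1) with $\psi(s,x)=(u*\varphi_r)(e^{(t-s)A}x)$. For $t\le1$ this gives

$$
\|\mu_t*\varphi_r\|\le C_r\,t\sup_{s\le t}\|\mu_s\|,
$$

where $C_r$ depends on $r$ and $\sup|F|$. Choose first $r$ and then $t_0$ so that $Cr^c+C_rt_0<1$. By (4.2), $\mu_t=0$ on $[0,t_0]$, and by iteration on $[0,T]$.

The one-dimensional marginals are thus unique for every initial time and initial law. By the usual conditioning argument [12, Theorem 4.4.2], the law of $X$ is unique. Finally, (2.1) expresses $Z$ as a function of $X$. ∎

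## 5. Averaging along Nearly Linear Families

This section is deterministic. By (R), we can fix $\eta\in(0,1/2)$ and $\kappa>0$ such that

$$
\beta_j+\frac{(1-\eta)(1/2-\eta)}{m_{kj}}>1+2\kappa
\tag{5.1}
$$

for every summand and every $j\ge k$. We set $p:=2/(1+\eta)<2$.

### 5.1 Variation Norms

For a path $e$ on an interval $I\subset[0,1]$, let $[e]_{q,I}$ be its $q$-variation seminorm. We put $\|e\|_I:=\sup_I|e|+[e]_{p,I}$, and note that this norm is submultiplicative. We write $\int g(\gamma)$ for the path $t\mapsto\int_0^tg(u,\gamma(u))\,du$.

For continuous paths and $q\in\{p,2\}$, Young's inequality [27] gives $[\int e\,dY]_{q,I}\le C\|e\|_I[Y]_{q,I}$. Suppose that $g$ is bounded and that the spectrum of $g(t,\cdot)$ lies in a fixed compact set. Its Taylor series then converges everywhere. Applying Young's inequality term by term, we obtain

$$
\Big[\int g(\gamma+e)-\int g(\gamma)\Big]_{q,I}\le C\sum_{\vartheta\ne0}\frac{\prod_l\|e_l\|_I^{|\vartheta_l|}}{\vartheta!}\Big[\int D^\vartheta g(\gamma)\Big]_{q,I}.
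\tag{5.2}
$$

Here $\vartheta=(\vartheta_l)$ runs over the multi-indices on the blocks on which $g$ depends, $|\vartheta_l|$ is the length of $\vartheta_l$, and those blocks of $e$ are assumed Lipschitz.

We also need a form of the Rademacher–Menshov inequality.

**Lemma 3.** *Divide $I$ into $M=2^a$ equal intervals $I_\nu$. For every continuous path $Y$,*

$$
[Y]_{2,I}^2\le C\sum_\nu[Y]_{2,I_\nu}^2+C(a+1)\sum_J|Y_J|^2,
$$

*where $J$ runs over the dyadic subintervals of $I$ of generations $0,\dots,a$, and $Y_J$ is the increment of $Y$ over $J$.*

Call positive weights $r=(r_1,\dots,r_n)$ *admissible for $I$* if $|I|r_l\le r_{l+1}\le r_l$ for all $l<n$. Put

$$
|z|_r=\max_l|z_l|/r_l,\qquad \|e\|_{r,I}=\max_l\|e_l\|_I/r_l,\qquad \mathcal Re=e-\int_0^\cdot Ae\,du.
$$

For $|u|\le|I|$ we have $|e^{uA}z|_r\le3|z|_r$. If $e$ is Lipschitz and vanishes at a point of $I$, then $\|e_l\|_I\le2|I|\,\|e_{l-1}\|_I+2[(\mathcal Re)_l]_{p,I}$. Induction on $l$ gives

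$$
\|e\|_{r,I}\le C\max_l\,[(\mathcal Re)_l]_{p,I}/r_l.
\tag{5.3}
$$

**Definition.** A set $\Gamma$ of càdlàg paths on $[0,1]$ is *$\varepsilon$-linear* if every difference $\delta$ of two of its elements is Lipschitz and satisfies

$$
[(\mathcal R\delta)_i]_{p,I}\le\varepsilon\max_{l\ge i}\|\delta_l\|_I\qquad\text{for all }i\text{ and }I.
$$

Let $s\in I$ and apply (5.3) to $e=\delta-e^{(\cdot-s)A}\delta(s)$. Since $r_l$ is non-increasing in $l$, we find $\|e\|_{r,I}\le C\varepsilon(\|e\|_{r,I}+|\delta(s)|_r)$. For small $\varepsilon$, it follows that

$$
\|\delta-e^{(\cdot-s)A}\delta(s)\|_{r,I}\le C\varepsilon|\delta(s)|_r,\qquad |\delta(t)|_r\le4|\delta(s)|_r\quad(s,t\in I).
\tag{5.4}
$$

### 5.2 First Averaging Control

Let $\lambda=(\lambda_k,\dots,\lambda_n)$ with $\lambda_l\in\{1,2,4,\dots\}$. Denote by $\mathcal C_k(\lambda)$ the class of Borel functions $g(t,x)$ with $|g|\le1$ whose spectrum in $x$ is contained in

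$$
\Xi=\big\{\xi:\ \xi_l=0\text{ for }l<k;\quad |\xi_l|\le2\lambda_l\text{ for }l\ge k;\quad|\xi_l|\ge\lambda_l/2\text{ if }\lambda_l>1\big\}.
$$

We define

$$
\tau:=\min_{j\ge k}\lambda_j^{-1/m_{kj}},\qquad S_I(g,\gamma):=\Big[\int g(\gamma)\Big]_{2,I}.
$$

The class $\mathcal C_k(\lambda)$ is invariant under time-dependent translations. By Bernstein's inequality, it is also invariant under $g\mapsto g_\vartheta:=\prod_l(2\lambda_l)^{-|\vartheta_l|}D^\vartheta g$. If $\|e_l\|_I\le1/\lambda_l$ for all $l\ge k$, then (5.2) and the Cauchy–Schwarz inequality give

$$
S_I(g,\gamma+e)^2\le C\sum_\vartheta\frac{2^{|\vartheta|}}{\vartheta!}S_I(g_\vartheta,\gamma)^2.
\tag{5.5}
$$

**Lemma 4 (First Averaging Control).** *There are $\varepsilon_1,C>0$ with the following property. Let $E$ be a Borel subset of a unit cube. Let $\Gamma=\{\gamma^x:x\in E\}$ be a measurable $\varepsilon_1$-linear family with $\gamma^x(0)=x$. If $k\ge2$ and $g\in\mathcal C_k(\lambda)$, then*

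$$
\int_ES_{[0,1]}(g,\gamma^x)^2\,dx\le C\tau^{1-\eta}.
$$

*Proof.* We may assume $\tau<1$. Let $M$ be a large power of $2$, and put $R=24(nM)^n$. We take $\varepsilon_1$ so small that $C\varepsilon_1R\le1$, where $C$ is the constant in (5.4). Until Step 4, constants do not depend on $M$ or $R$.

For $0<\ell\le1$, define

$$
r_l(\ell):=\min\Big\{1,\ \min_{j\ge k}\lambda_j^{-1}\ell^{-(j-l)_+}\Big\},\qquad |z|_\ell:=|z|_{r(\ell)}.
$$

These weights are admissible for intervals of length $\ell$. They satisfy $r_l(\ell)\le1/\lambda_l$ for $l\ge k$, and

$$
r_l(M\ell)\le r_l(\ell)\le M^nr_l(M\ell)\qquad(M\ell\le1).
$$

For $I=[s,s+\ell]$, let $P_Iz$ be the path $t\mapsto e^{(t-s)A}z$. Call a subset $\mathcal N\subset\Gamma$ *$I$-separated* if $|\gamma(s)-\gamma'(s)|_\ell\ge R$ for any two distinct elements. By (5.4), the set $\{\gamma(s):\gamma\in\Gamma\}$ has diameter at most $4$, so such subsets are finite. The quantity we propagate is

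$$
K(\ell):=\sup\ \sum_{\gamma\in\mathcal N}\int_{|z|_\ell\le R}S_I(g,\gamma+P_Iz)^2\,dz.
$$

The supremum is over all $I$ of length $\ell$, all $I$-separated $\mathcal N$, and all $g\in\mathcal C_k(\lambda)$.

*Step 1: a majorant.* We claim that for each such $I$ and $g$ there is a function $\Theta_{I,g}\ge0$ with $\int\Theta_{I,g}\le CK(\ell)$ and

$$
S_I(g,\gamma+P_Iz)^2\le\Theta_{I,g}(\gamma(s)+z)\qquad\text{for all }\gamma\in\Gamma,\ |z|_\ell\le3R.
\tag{5.6}
$$

Take a maximal $I$-separated set $\mathcal N$. Given $\gamma$, choose $\gamma^0\in\mathcal N$ such that $\delta=\gamma-\gamma^0$ satisfies $|\delta(s)|_\ell<R$. With $y=\gamma(s)+z$, we have

$$
\gamma+P_Iz=\gamma^0+P_I(y-\gamma^0(s))+e,\qquad e=\delta-P_I\delta(s).
$$

By (5.4), $\|e\|_{r(\ell),I}\le1$. Thus (5.5) proves (5.6) with

$$
\Theta_{I,g}(y)=C\sum_\vartheta\frac{2^{|\vartheta|}}{\vartheta!}\sum_{\gamma^0\in\mathcal N}\mathbf 1_{\{|y-\gamma^0(s)|_\ell\le4R\}}\,S_I\big(g_\vartheta,\gamma^0+P_I(y-\gamma^0(s))\big)^2.
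$$

To bound its integral, cover the box of radius $4R$ by $4^{nd}$ translates of the box of radius $R$. A translation by $z_0$ replaces $g_\vartheta$ by $g_\vartheta(t,\cdot+e^{(t-s)A}z_0)$, which belongs to $\mathcal C_k(\lambda)$. Hence $\int\Theta_{I,g}\le CK(\ell)$.

*Step 2: orthogonality.* Let $\ell>\tau$. Divide $I=[s,s+M\ell]$ into intervals $I_\nu=[s_\nu,s_\nu+\ell]$, $1\le\nu\le M$. Fix a Schwartz function $\phi$ with $|\phi|\ge1$ on $[-1,1]^{nd}$ and with spectrum in that cube. For a fixed path $\gamma$, put

$$
\phi_R(z)=\phi\Big(\big(z_l/(Rr_l(M\ell))\big)_l\Big),\qquad
v_\nu(z)=\phi_R(z)\int_{I_\nu}g\big(t,\gamma(t)+e^{(t-s)A}z\big)\,dt.
$$

We claim that each frequency $\zeta$ lies in the spectrum of at most $4nd$ of the functions $v_\nu$.

If $\zeta$ lies in the spectrum of $v_\nu$, then for some $t\in I_\nu$ and $\xi\in\Xi$,

$$
e^{-(t-s)A^*}\zeta=\xi+\theta,\qquad|\theta_l|\le\frac3{Rr_l(M\ell)}\le\frac1{8n^nr_l(\ell)}.
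$$

Since $\ell>\tau$, we have $r_{k-1}(\ell)<1$. Thus $r_{k-1}(\ell)=\lambda_j^{-1}\ell^{-m}$ for some $j\ge k$, where $m=j-k+1$. For this $j$ we have $\lambda_j>1$, and admissibility gives $r_j(\ell)=1/\lambda_j$.

Consider the $\mathbb R^d$-valued polynomial $q(u)=(e^{-(u-s)A^*}\zeta)_{k-1}$, whose degree is less than $n$. Its $m$-th derivative is $(-1)^m(e^{-(u-s)A^*}\zeta)_j$. Because $\xi_{k-1}=0$ and $|\xi_j|\ge\lambda_j/2$, we obtain

$$
|q(t)|\le\frac{\lambda_j\ell^m}{8n^n},\qquad|q^{(m)}(t)|\ge\frac{3\lambda_j}8.
$$

A scalar polynomial $\tilde q$ of degree less than $n$, with no complex root at distance less than $\ell$ from $t$, satisfies $|\tilde q^{(m)}(t)|\le(n/\ell)^m|\tilde q(t)|$. Therefore $t$ is within distance $\ell$ of a root of a non-zero coordinate of $q$. There are at most $nd$ such roots, and they do not depend on $\nu$. This proves the claim.

By Plancherel's theorem, $\|\sum v_\nu\|_{L^2}^2\le4nd\sum\|v_\nu\|_{L^2}^2$ for any set of indices. Applying this to each dyadic interval in Lemma 3, we get

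$$
\int_{|z|_{M\ell}\le R}S_I(g,\gamma+P_Iz)^2dz\le C(\log M)^2\sum_\nu\int|\phi_R(z)|^2S_{I_\nu}(g,\gamma+P_Iz)^2dz.
\tag{5.7}
$$

*Step 3: the recursion.* Let $\mathcal N$ be $I$-separated, and fix $\nu$. On $I_\nu$ we have $P_Iz=P_{I_\nu}z'$, where $z'=e^{(s_\nu-s)A}z$. This change of variables preserves volume, and $|z'|_\ell\le|z'|_{M\ell}\le3|z|_{M\ell}$. By Step 1, for any $\tilde g\in\mathcal C_k(\lambda)$,

$$
\sum_{\gamma\in\mathcal N}\int_{|z|_{M\ell}\le R}S_{I_\nu}(\tilde g,\gamma+P_Iz)^2dz
\le\sum_{\gamma\in\mathcal N}\int_{|z'|_{M\ell}\le3R}\Theta_{I_\nu,\tilde g}(\gamma(s_\nu)+z')\,dz'\le CK(\ell).
\tag{5.8}
$$

For the last inequality, note that the points $\gamma(s_\nu)$ are $R/4$-separated in the norm $|\cdot|_{M\ell}$, by (5.4). The boxes around them therefore have bounded overlap.

Now tile $\mathbb R^{nd}$ by translates of $\{|z|_{M\ell}\le R\}$ in the right-hand side of (5.7). On each tile, absorb the translation into $g$ and apply (5.8). The suprema of $|\phi_R|^2$ over the tiles have sum at most $C$. We conclude that

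$$
K(M\ell)\le C_1M(\log M)^2K(\ell)\qquad(\tau<\ell\le1/M).
$$

*Step 4: iteration.* Fix $M$ with $C_1(\log M)^2\le M^\eta$. This also fixes $R$ and $\varepsilon_1$.

We have $K(\ell)\le C\ell^2$ for every $\ell$. Indeed $S_I\le\ell$, and the boxes around a separated set have bounded overlap and lie in a set of diameter at most $4+2R$. Let $\ell$ be the smallest number of the form $M^{-a}$, with $a\ge0$ an integer, that exceeds $\tau$. Then

$$
K(1)\le\ell^{-1-\eta}K(\ell)\le C\ell^{1-\eta}\le C\tau^{1-\eta}.
$$

Finally, (5.6) with $I=[0,1]$ and $z=0$ gives $S_{[0,1]}(g,\gamma^x)^2\le\Theta_{I,g}(x)$. Integrating over $E$ completes the proof. ∎

## 6. Construction of the Flow

Let $\varepsilon>0$ be small and suppose that $[F]\le\varepsilon$. We fix a unit cube $Q$. The symbols $\mathbf P$ and $\mathbf E$ refer to a point $x$ uniformly distributed in $Q$ and an independent noise $Z$. Let $\mathcal F_t$ be generated by $x$ and the noise up to time $t$.

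### 6.1 Good Events

For a summand $f$ of $F$ and $b\ge1$, put $\Delta^bf=f^b-f^{b-1}$. For $\rho\in\{1,2\}$, define

$$
V_I^{b,\rho}(\gamma)=\sum_f\sum_\vartheta\frac{(\rho2^{-b})^{|\vartheta|}}{\vartheta!}\Big[\int D^\vartheta\Delta^bf(\gamma)\Big]_{p,I},
\qquad
\omega_I^N(\gamma)=[F]\,|I|+\sum_{b=1}^N2^bV_I^{b,1}(\gamma).
$$

We record three properties. First, (5.2) and the binomial formula give

$$
V_I^{b,1}(\gamma+e)\le CV_I^{b,2}(\gamma)\qquad\text{if }\|e\|_I\le2^{-b}.
\tag{6.1}
$$

Second, for a summand $f$ of type $(i,k)$,

$$
\Big[\int f^N(\gamma)-\int f^N(\gamma')\Big]_{p,I}\le C\big(\omega_I^N(\gamma)+\omega_I^N(\gamma')\big)\max_{l\ge k}\|\gamma_l-\gamma'_l\|_I.
\tag{6.2}
$$

To see this, call the maximum $a$. The term $f^0$ is Lipschitz with constant $C[F]$. If $2^ba\le1$, then (5.2) bounds the contribution of $\Delta^bf$ by $C2^baV_I^{b,1}(\gamma)$. If $2^ba>1$, we bound the two integrals separately, by $V_I^{b,1}(\gamma)$ and $V_I^{b,1}(\gamma')$.

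Third, since $p\le2$, Minkowski's inequality gives, for non-overlapping intervals $J\subset I$,

$$
\sum_J\omega_J^N(\gamma)^2\le\omega_I^N(\gamma)^2.
\tag{6.3}
$$

We now define

$$
G_t^N:=\big\{(x,z):\ V^{b,2}_{[0,t]}(X^{b-1}(x,z))\le\varepsilon2^{-(1+\kappa)b}\ \text{ for }1\le b\le N\big\}.
$$

These events are $\mathcal F_t$-measurable, decrease in $t$ and $N$, and do not depend on $Q$. The set $G_t^0$ is the whole space.

**Lemma 5 (Stability).** *If $\varepsilon$ is small, then on $G_t^N$,*

$$
\|X^b-X^{b-1}\|_{[0,t]}\le C_*\varepsilon2^{-(1+\kappa)b}\quad(1\le b\le N),\qquad\omega^N_{[0,t]}(X^N)\le C\varepsilon.
$$

*Proof.* We argue by induction on $N$, the case $N=0$ being clear. Let $e=X^N-X^{N-1}$. Consider an interval $I=[0,t']\subset[0,t]$ on which $\|e\|_I\le2^{-N}$.

If $4C_*\varepsilon\le1$, then for every $b\le N$, both $X^{N-1}$ and $X^N$ are within $2^{-b}$ of $X^{b-1}$ in the norm $\|\cdot\|_I$. By (6.1),

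$$
\omega_I^N(X^{N-1})+\omega_I^N(X^N)\le C\varepsilon,
$$

with $C$ independent of $C_*$. Moreover,

$$
\mathcal Re=\int F^N(X^N)-\int F^N(X^{N-1})+\int\Delta^NF(X^{N-1}).
$$

Thus (5.3) with unit weights and (6.2) give $\|e\|_I\le C\varepsilon\|e\|_I+C\varepsilon2^{-(1+\kappa)N}$. With $C_*=2C$ and $\varepsilon$ small, we obtain

$$
\|e\|_I\le C_*\varepsilon2^{-(1+\kappa)N}<2^{-N}.
$$

The norm $\|e\|_{[0,t']}$ is continuous in $t'$ and vanishes at $t'=0$. Hence we can take $t'=t$. ∎

By Lemma 5 and (6.2), for each fixed $z$,

$$
\text{the family }\{X^N(x,z):(x,z)\in G^N_1\}\text{ is }C\varepsilon\text{-linear}.
\tag{6.4}
$$

### 6.2 Second Averaging Control

**Lemma 6 (Second Averaging Control).** *If $\varepsilon$ is small, then for all $N\ge0$, $1\le k\le n$ and $g\in\mathcal C_k(\lambda)$,*

$$
\mathbf E\big[\mathbf 1_{G_1^N}S_{[0,1]}(g,X^N)\big]\le C\tau^{1/2-\eta}.
$$

*Proof.* For $k\ge2$, this follows from (6.4) and Lemma 4, applied for each fixed noise.

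Let $k=1$. Here the cancellation comes from the noise, and we use a martingale decomposition of the kind that underlies stochastic sewing [18]. We drop the index $N$, and we may assume that $\tau$ is small. Let $h\in[\tau^{1-a},2\tau^{1-a})$ be dyadic, where $a>0$ will be chosen below. For $s\in\{0,h,\dots,1-2h\}$, put

$$
Y_s=\mathbf 1_{G_s}\int_{s+h}^{s+2h}g(t,X(t))\,dt,\qquad\bar Y_s=\mathbf E[Y_s\mid\mathcal F_s].
$$

The variables $Y_s-\bar Y_s$ are bounded by $2h$. Two of them are orthogonal when their indices differ by at least $2h$. On $G_1$ all the indicators equal $1$. Applying Lemma 3 to the path $\int g(X)$ minus the piecewise linear path with increments $\bar Y_s$, we find

$$
\mathbf E\big[\mathbf 1_{G_1}S_{[0,1]}(g,X)\big]\le Ch^{1/2}\log(1/h)+\sum_s\mathbf E|\bar Y_s|.
\tag{6.5}
$$

*Resampling the small jumps.* Fix $s$ and let $J=[s,s+2h]$. Let $Z^\flat$ be the part of $Z$ after time $s$ made of the compensated jumps of size at most $h^{1/\alpha}$. If $\alpha=2$, let it be the whole increment after $s$. Replace $Z^\flat$ by an independent copy, and keep $x$ and the rest of the noise. We mark the resulting objects with a prime. On $J$, set

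$$
W(t)=\int_s^te^{(t-u)A}B\,dZ^\flat(u),\qquad\delta=X-X',\qquad e=\delta-(W-W').
$$

Then $X-e=(X'-W')+W$, and $W$ is independent of $\mathcal F_s$ and $X'-W'$ jointly.

Choose $j$ with $\lambda_j=\tau^{-H_j}$. On the spectrum of $g(t,\mathbb T_h\cdot)$ we have $|\xi_j|\ge\frac12\tau^{-aH_j}$. Lemma 1 and repeated integration by parts therefore give

$$
\big|\mathbf E[g(t,X(t)-e(t))\mid\mathcal F_s]\big|\le\sup_y|\mathbf Eg(t,y+W(t))|\le Ch,\qquad t\in[s+h,s+2h].
\tag{6.6}
$$

*Control of the error.* Put

$$
U=\max_lh^{-H_l}\|e_l\|_J,\qquad\Lambda=1+h^{-1/\alpha}\sup_J|Z-Z'|.
$$

Since only small jumps were resampled, $\mathbf E\Lambda^2\le C$. We have $\sup_J|\delta_1|\le h^{H_1}(U+\Lambda)$, and $\|\delta_l\|_J\le Ch^{H_l}(U+\Lambda)$ for $l\ge2$. Moreover, $e(s)=0$ and

$$
\dot e=Ae+F^N(t,X)-F^N(t,X').
$$

We estimate the $p$-variation on $J$ that each summand of $F$ contributes to $\mathcal Re$.

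- A summand that does not depend on $x_1$ and acts on level $i$ contributes at most $C(\omega_J(X)+\omega_J(X'))h^{H_i}(U+\Lambda)$, by (6.2).
- For a summand of type $(1,1)$, (R) gives $\beta_lH_l>H_1-1/2$ for all $l$. Its Hölder bound then shows that it contributes at most $C\varepsilon h^{H_1+1/2}(U+\Lambda)$.

By (5.3) with $r_l=(2h)^{H_l}$,

$$
U\le C\big(\varepsilon h^{1/2}+\omega_J(X)+\omega_J(X')\big)(U+\Lambda).
$$

On $G_{s+2h}\cap G'_{s+2h}$, Lemma 5 allows us to absorb $U$ into the left-hand side. Also, $\lambda_l\le\tau^{-H_l}$ for all $l$, so that

$$
|g(t,X(t))-g(t,X(t)-e(t))|\le C(h/\tau)^{H_n}U.
$$

Outside $G_{s+2h}\cap G'_{s+2h}$ we bound this difference by $2$. The primed and unprimed objects have the same law, and $G_s=G_s'$. Using (6.6) and the Cauchy–Schwarz inequality, we obtain

$$
\mathbf E|\bar Y_s|\le Ch\Big((h/\tau)^{H_n}\big(h^{1/2}+\|\mathbf 1_{G_{s+2h}}\omega_J(X)\|_{L^2(\mathbf P)}\big)+\mathbf P(G_s\setminus G_{s+2h})\Big).
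$$

*Summation.* The events $G_t$ decrease, so $\sum_s\mathbf P(G_s\setminus G_{s+2h})\le2$. By (6.3) and Lemma 5,

$$
\sum_s\mathbf 1_{G_{s+2h}}\,\omega_{[s,s+2h]}(X)^2\le C.
$$

Hence $\sum_s\mathbf E|\bar Y_s|\le C(h/\tau)^{H_n}h^{1/2}$. We insert this in (6.5) and choose $a$ with $a(H_n+1)<\eta$. ∎

### 6.3 Proof of Proposition 2

Let $f$ be a summand of type $(i,k)$ and let $b\ge1$. A Littlewood–Paley decomposition in each of the blocks $x_k,\dots,x_n$ writes $\Delta^bf$ as a sum of at most $(b+1)^n$ terms $f_\lambda$, with $\max_l\lambda_l=2^b$.

For each term, choose $j$ with $\lambda_j=2^b$. Then $\tau\le2^{-b/m_{kj}}$. By Hölder continuity in $x_j$, each coordinate of $f_\lambda$ equals $C[F]2^{-b\beta_j}g$ for some $g\in\mathcal C_k(\lambda)$.

Hölder's inequality gives $[Y]_p\le[Y]_1^\eta[Y]_2^{1-\eta}$. Thus

$$
\Big[\int D^\vartheta g(\gamma)\Big]_{p,[0,1]}\le2^{(b+1)|\vartheta|}S_{[0,1]}(g_\vartheta,\gamma)^{1-\eta}.
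$$

Lemma 6, Jensen's inequality and (5.1) now yield

$$
\mathbf E\big[\mathbf 1_{G_1^{b-1}}V^{b,2}_{[0,1]}(X^{b-1})\big]\le C[F]2^{-(1+2\kappa)b}.
$$

By Markov's inequality, $\mathbf P(G_1^{b-1}\setminus G_1^b)\le C[F]\varepsilon^{-1}2^{-\kappa b}$.

Put $G=\bigcap_NG_1^N$. Summing over $b$ proves (i), with $C_0=C/\varepsilon$. Lemma 5 proves (ii). Finally, (6.4) and (5.4) with unit weights give the inequality in (iii) for each $X^N$, with constant $C\varepsilon$. We choose $\sigma_0=\varepsilon$ so small that $C\varepsilon\le\varepsilon_0$, and let $N\to\infty$. ∎

## 7. Counterexamples

We prove Theorem 2. We write $x_{l,a}$ for the $a$-th coordinate of the block $x_l$.

### 7.1 Below the Weak Threshold

This is the Peano example of [24, 6, 21]. Let the only non-zero coordinate of $F$ be

$$
F_{i,1}(x)=\operatorname{sgn}(x_{j,1})\min(1,|x_{j,1}|)^\beta.
$$

The hypothesis of (a) says that $b:=(j-i+1)/(1-\beta)<H_j$. Almost surely, $\sup_{s\le t}|Z(s)|=o(t^\rho)$ as $t\to0$ for every $\rho<1/\alpha$. Hence $O_j(t)=o(t^b)$.

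Start from the point whose only non-zero coordinate is $x_{j,1}=\epsilon>0$. Then $Y=X_{j,1}$ satisfies

$$
Y(t)=\epsilon+O_{j,1}(t)+\int_0^t\frac{(t-s)^{j-i}}{(j-i)!}F_{i,1}(X(s))\,ds.
$$

If $Y(s)\ge c_0s^b$ for $s<t\le1$, with $c_0<1$, the integral is at least $c\,c_0^\beta t^b$. Choose $c_0$ so small that $c\,c_0^\beta\ge2c_0$. Then choose $t_0\le\min(1,T)$ such that $|O_j(t)|\le c_0t^b$ on $[0,t_0]$ with probability at least $3/4$.

On this event, the bound $Y(s)\ge c_0s^b$ on $[0,t)$ implies $Y(t)\ge\epsilon+c_0t^b$. By right-continuity, the bound persists up to $t_0$. In the same way, $Y(t_0)\le-c_0t_0^b$ on this event if we start from $-\epsilon$.

Let $\epsilon\to0$ and use the compactness principle. We obtain two solutions from the origin with a common noise. At time $t_0$, one has $X_{j,1}>0$ and the other has $X_{j,1}<0$, each with probability at least $3/4$. Their laws differ, which proves (a).

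### 7.2 Below the Strong Threshold

Put $m=m_{kj}$. A bounded Hölder function is also Hölder with any smaller exponent. We may therefore increase $\beta$ and assume that $m-1<\beta m<m-\frac12$. Choose $a>0$ with $m/(1+a)>\beta m+\frac12$. For $\nu\ge\nu_0-1$, where $\nu_0$ is large, set

$$
\tau_\nu=2^{-\lceil(1+a)^\nu\rceil},\qquad\epsilon_\nu=2^{(n+2)\nu}\tau_\nu^m.
$$

**The drift.** For $\nu\ge\nu_0$, call $[2^{-\nu-1},2^{-\nu})$ the *stage $\nu$*. Outside these stages the drift is zero. In each stage, one of the coordinates $1,2$ is *active* and the other is *passive*. The roles are exchanged from one stage to the next. We write $\bar x_l$ for the passive coordinate of $x_l$.

Divide stage $\nu$ into windows $J=[t_J,t_J+\tau_\nu)$. For $t\in J$ and $k\le l\le j$, put

$$
w_l=2^\nu\tau_\nu^{m_{kl}},\qquad u_l(t,x)=\frac1{w_l}\sum_{b=0}^{l-k}\frac{(t_J-t)^b}{b!}\,\bar x_{l-b}.
$$

Let $\psi$ be a smooth function on $\mathbb R^{j-k+1}$, equal to $1$ for $|u|\le2$ and to $0$ for $|u|\ge3$. Let $\varsigma_{J,q}$ be independent uniform signs, independent of $Z$. For $t\in J$, the active coordinate of $F_i$ is

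$$
\tau_\nu^{\beta m}\sum_{q\in\mathbb Z^{j-k+1}}\varsigma_{J,q}\,\psi(u(t,x)-q),
$$

and all the other coordinates of $F$ vanish.

We have $|F|\le C\tau_\nu^{\beta m}$. Since $w_{l+1}=\tau_\nu w_l$, we also have $|D_{x_l}F|\le C\tau_\nu^{\beta m}/w_l$. Thus $F$ is bounded and $\beta$-Hölder in $x_j$. It is Lipschitz in $x_l$ for $l<j$, because $m_{kl}\le m-1<\beta m$. These bounds are uniform in time and in the signs.

For $\bar\nu\ge\nu_0$, let $X,X'$ solve (2.1) with the Lipschitz drift $F\mathbf 1_{\{t\ge2^{-\bar\nu-1}\}}$ and a common noise. Take $X(0)=0$. Let $X'(0)$ differ from it only by $\epsilon_{\bar\nu}$ in the coordinate of block $i$ that is passive in stage $\bar\nu$. The difference $\delta=X'-X$ vanishes on all levels $l<i$. Define

$$
E_\nu=\{|\bar\delta_i(2^{-\nu-1})|\ge\epsilon_\nu\},
$$

where the bar refers to the coordinate that is passive for the index $\nu$. The event $E_{\bar\nu}$ is certain. We claim that, for $\nu_0\le\nu\le\bar\nu$,

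$$
\mathbb P(E_\nu\setminus E_{\nu-1})\le C2^{-\alpha\nu/2},
\tag{7.1}
$$

where the probability is taken over both the noise and the signs.

**Separation in most windows.** During stage $\nu$, the passive coordinates follow the linear equation, and do not depend on the signs of that stage. On $E_\nu$, the function $\bar\delta_j$ is a polynomial of degree $j-i$, whose leading coefficient has modulus at least $\epsilon_\nu/(j-i)!$. At least half of the times $t_J$ are at distance at least $2^{-\nu-1}/(8n)$ from all its roots. At these times,

$$
|\bar\delta_j(t_J)|\ge c\,2^{-n\nu}\epsilon_\nu\ge6w_j.
\tag{7.2}
$$

Call a window *calm* if $|u(t,X(t))-u(t_J,X(t_J))|\le1$ for all $t\in J$, and the same holds for $X'$. Along a solution,

$$
du_l=\frac{(t_J-t)^{l-k}}{(l-k)!\,w_l}\,dW,
$$

where $W=\bar Z$ if $k=1$, and $W=\int\bar X_{k-1}\,dt$ if $k\ge2$. Integration by parts bounds the displacement of $u$ on $J$ by

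$$
2^{1-\nu}\tau_\nu^{-m_{kk}}\sup_J|W-W(t_J)|.
$$

The random variable $\tau_\nu^{-m_{kk}}\sup_J|W-W(t_J)|$ has a bounded moment of order $\alpha/2$. For $k=1$ this follows from scaling, and for $k\ge2$ from the bound $|X|\le C+|O|$. Hence each window fails to be calm with probability at most $C2^{-\alpha\nu/2}$. By Markov's inequality, at least three quarters of the windows are calm, except on an event of probability at most $C2^{-\alpha\nu/2}$.

**Amplification.** Condition on $Z$ and on the signs used before stage $\nu$. Suppose that $E_\nu$ holds and that three quarters of the windows are calm. The active coordinate of $\delta_i(2^{-\nu})$ is an affine function of the signs of stage $\nu$.

At least $N=2^{-\nu-3}/\tau_\nu$ windows are calm and satisfy (7.2). In such a window, let $q$ be a lattice point nearest to $u(t_J,X(t_J))$. Throughout $J$, the bump $\psi(u-q)$ equals $1$ along $X$ and $0$ along $X'$. The coefficient of $\varsigma_{J,q}$ therefore has modulus $\tau_\nu^{\beta m+1}$.

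We now use the Erdős–Littlewood–Offord inequality [11]. If a sum with independent uniform signs has at least $N$ coefficients of modulus at least $\rho$, it lies in a given interval of length $2L$ with probability at most $C(1+L/\rho)N^{-1/2}$. The active coordinate of stage $\nu$ is passive for the index $\nu-1$. Hence $E_{\nu-1}$ fails with conditional probability at most

$$
C\big(1+\epsilon_{\nu-1}\tau_\nu^{-\beta m-1}\big)N^{-1/2}\le C2^{C\nu}\Big(\tau_\nu^{1/2}+\tau_\nu^{\frac m{1+a}-\beta m-\frac12}\Big).
$$

Both exponents are positive, and $\tau_\nu$ decreases super-exponentially. This proves (7.1).

**Conclusion.** For large $\nu_0$, summing (7.1) gives

$$
\mathbb P\big(|\delta(2^{-\nu_0})|\ge\epsilon_{\nu_0-1}\big)\ge\tfrac12\qquad\text{for every }\bar\nu.
$$

By the reverse Fatou lemma, there is a deterministic choice of signs for which this event has probability at least $1/4$, with respect to the noise alone, for infinitely many $\bar\nu$. Fix these signs and let $\bar\nu\to\infty$ along this sequence. The compactness principle gives two solutions from the origin, with drift $F$ and a common noise, which differ with probability at least $1/4$.

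If the original exponent $\beta$ exceeds $H_{i-1}/H_j$, then (W) holds. By Proposition 1, the law of $(X,Z)$ is unique. If one solution were a function of $Z$, every solution would be the same function of $Z$, contradicting what we have just proved. Hence there is no strong solution. This proves (b). ∎

## Appendix. Technical Tools

*Proof of Lemma 1.* The exponent $\Psi^\flat$ of the small-jump part is smooth, its derivatives have polynomial growth, and $\Psi^\flat\ge\Psi-C$. The characteristic function of $O^\flat(t)$ is

$$
\exp\Big(-\int_0^t\Psi^\flat\Big(\sum_l\frac{u^{l-1}}{(l-1)!}\xi_l\Big)du\Big).
$$

By (ND), homogeneity and compactness of the unit sphere, the integral is at least $c|\xi|^\alpha-C$ for $t\in[1,2]$. These characteristic functions are therefore bounded in the Schwartz class, and so are the densities. The density $p^{ou}$ is the convolution of the density of $O^\flat(1)$ with a probability measure. ∎

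*Proof of Lemma 3.* Take a partition of $I$. Cut each of its intervals into a union of intervals $I_\nu$ and at most two end pieces, each contained in a single $I_\nu$. The end pieces contribute at most $C\sum_\nu[Y]_{2,I_\nu}^2$.

Each union splits into dyadic intervals, with at most two in each generation. By the Cauchy–Schwarz inequality, its squared increment is at most $2(a+1)$ times the sum of their squared increments. No dyadic interval is used twice, and the claim follows. ∎
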